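\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Collisions for Klein-Gordon equations]{Inelasticity of multi-soliton collisions for Klein-Gordon equations}
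\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a solution of the nonlinear Klein-Gordon equation in three space dimensions that converges exponentially, in one time direction, to a sum of $N\ge2$ solitons with radial profiles and distinct velocities. We prove that in the other time direction this solution either is unbounded in the energy space or carries nonzero radiation. Thus collisions are never elastic. The number of solitons, their velocities and their positions are arbitrary. Nothing is assumed about the outcome of the collision or about the linearized operators. The theorem holds for every $C^2$ nonlinearity of at most cubic growth that vanishes near zero, such as the cubic one cut off below an arbitrarily small amplitude. It also holds for Baire generic nonlinearities in a Banach space containing the cubic one. The exact cubic equation is not covered. The main tool is a theorem on separation of singularities for holomorphic functions on the complex mass shell.
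\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study real-valued solutions of
\begin{equation}\label{eq:kg}
\partial_t^2\psi-\Delta\psi+\psi=f(\psi),\qquad (t,x)\in\R^{1+3},
\end{equation}
the model case being $f(\psi)=\psi^3$. A \emph{bound state} is a nonzero solution $Q\in H^1(\R^3)$ of
\[
-\Delta Q+Q=f(Q).
\]
The basic example is the positive radial ground state \cite{BL}. For a velocity $\beta\in\R^3$, $|\beta|<1$, put
\[
\gamma=(1-|\beta|^2)^{-1/2},\qquad \Lambda_\beta x=x+(\gamma-1)\frac{(\beta\cdot x)\beta}{|\beta|^2}.
\]
By Lorentz invariance, a bound state $Q_j$, a velocity $\beta_j$ and a point $x_j$ determine a solution of \eqref{eq:kg}, the soliton
\begin{equation}\label{eq:sol}
\cQ_j(t,x)=Q_j\big(\Lambda_{\beta_j}(x-x_j-\beta_jt)\big).
\end{equation}

A pure multi-soliton is a solution that approaches a sum $\cQ_1+\dots+\cQ_N$ as $t\to+\infty$. For the cubic equation, Chen and Jendrej \cite[Theorems 1.8 and 1.9]{CJ} classified those built on ground states with distinct velocities. They showed that the convergence is always exponential, and that these solutions form an $N$-dimensional manifold once the asymptotic parameters are fixed. This describes the times at which the solitons move apart. Followed backwards, the solitons approach one another and interact. What happens then is the \emph{collision problem}, which is set aside in \cite{CJ}.

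In integrable models such as the one-dimensional sine-Gordon equation, the solitons emerge from a collision and nothing else is produced. In other models one expects every collision to produce radiation. This is the mechanism that should drive soliton resolution. In this paper we prove that radiation is always produced, for any number of solitons and any distinct velocities, for two classes of nonlinearities that come arbitrarily close to the cubic one.

\subsection{Related literature}

Pure multi-solitons for Klein-Gordon equations were constructed by C\^ote-Mu\~noz \cite{CMu} from ground states and by C\^ote-Martel \cite{CMa} from arbitrary bound states. These solutions converge exponentially. The second paper is written for power nonlinearities. It notes that the method extends to more general subcritical ones, and that the behavior as $t\to-\infty$ is unknown. Before \cite{CJ}, Friederich \cite{Fr} obtained a classification under an algebraic rate of convergence. Two-solitons with equal velocities were constructed by Aryan \cite{Ar}.

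The first proofs of inelasticity are due to Martel-Merle, for two solitons of the quartic KdV equation with very different or nearly equal speeds \cite{MM1,MM2}. See Mu\~noz \cite{Mu} for general nonlinearities, and Moutinho \cite{Mo} and Pilod-Valet \cite{PV} for collisions in other models. These works rely on a small parameter. Closer in spirit to the present paper are two works of Martel-Merle that detect inelasticity from the asymptotics at large times, without following the collision. The first treats $N$ solitons of the quartic KdV equation in an explicit range of speeds, using exponential tails \cite{MM3}. The second treats the energy-critical wave equation in dimension five, using channels of energy \cite{MM4}; see also \cite{MM5}. For the role of such statements in soliton resolution, see \cite{DKM,JL,CDKM}. We know of no published inelasticity theorem for \eqref{eq:kg} in dimension larger than one. A counterpart in quantum field theory is the theorem of Aks \cite{Aks} that scattering implies particle production.

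Several tools are borrowed. The definition of radiation as a weak limit and the use of both Duhamel formulas follow Tao \cite{Tao}. Convex functions of $x/t$ which are flattened where the interaction acts come from $N$-body scattering theory; see Graf \cite{Graf} and Derezi\'nski \cite{De}. The last step of the proof adapts to negative energy a uniqueness theorem of Ramm \cite{Ramm}, with the reduction to a Weyl function used by Horv\'ath \cite{Ho}.

\subsection{Basic settings}

We write $\bs\psi=(\psi,\partial_t\psi)$ and work in the energy space $\cH=H^1(\R^3)\times L^2(\R^3)$. As in \cite{CJ}, $e^{tJH_0}$ denotes the free Klein-Gordon group on $\cH$. Nonlinearities are taken from the Banach space
\[
\cX=\Big\{f\in C^2(\R):\ f(0)=f'(0)=f''(0)=0,\ \ \|f\|_{\cX}=\sup_{s\in\R}\frac{|f''(s)|}{\langle s\rangle}<\infty\Big\},
\]
which contains $s^3$. For $f\in\cX$, equation \eqref{eq:kg} is locally well posed in $\cH$, and a solution can be continued as long as it stays bounded in $\cH$. We set
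\[
\cX_0=\{f\in\cX:\ f=0\text{ on }[-\delta,\delta]\text{ for some }\delta>0\}.
\]
This subspace is dense. Indeed, if $\chi\in C_c^\infty(\R)$ equals $1$ near $0$, then $(1-\chi(s/\delta))f(s)\to f(s)$ in $\cX$ as $\delta\to0$.

\begin{defn}\label{def:pure}
A solution $\psi$ of \eqref{eq:kg} is a \emph{pure $N$-soliton} if there are radial bound states $Q_1,\dots,Q_N$, distinct velocities $\beta_j$, points $x_j$ and a number $\rho>0$ such that, for all large $t$,
\begin{equation}\label{eq:pure}
\Big\|\bs\psi(t)-\sum_{j=1}^N\bs\cQ_j(t)\Big\|_{\cH}\lesssim e^{-\rho t}.
\end{equation}
\end{defn}

The profiles may be ground states of either sign or radial excited states, and they need not be equal.

If a solution is bounded in $\cH$ as $t\to\pm\infty$, then the weak limit
\[
\bs\psi_\pm=\operatorname*{w-lim}_{t\to\pm\infty}e^{-tJH_0}\bs\psi(t)
\]
exists in $\cH$; see Section~\ref{ssec:rad}. We call it the \emph{radiation field}. Whenever $\psi$ decomposes into solitons and a free wave, the free wave is $e^{tJH_0}\bs\psi_\pm$. The definition does not presuppose such a decomposition.

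\subsection{Main results}

\begin{thm}\label{thm:main}
Let $f\in\cX_0$, and let $\psi$ be a pure $N$-soliton with $N\ge2$. If $\bs\psi$ is bounded in $\cH$ on its maximal interval of existence, which is then $\R$, then $\bs\psi_-\ne0$.
\end{thm}

Reversing time, we can say that when two or more solitons come in from infinity, either the energy norm becomes unbounded or radiation is emitted. The same is true for most nonlinearities in $\cX$.

\begin{thm}\label{thm:generic}
The set of $f\in\cX$ for which the conclusion of Theorem~\ref{thm:main} holds for all $N\geq 2$ and all pure $N$-solitons is a dense $G_\delta$ subset of $\cX$.
\end{thm}

\begin{cor}\label{cor:main}
Let $f$ belong to $\cX_0$ or, more generally, to the set of Theorem~\ref{thm:generic}. Let $\psi$ be a pure $N$-soliton with $N\ge2$. Then there is no decomposition
\[
\bs\psi(t)=\sum_{j=1}^M\bs U_j\big(t,\cdot-y_j(t)\big)+o_{\cH}(1),\qquad t\to-\infty,
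\]
in which the functions $\bs U_j(t)$ stay in a compact subset of $\cH$. In particular, $\psi$ is not asymptotic as $t\to-\infty$ to a sum of solitons or breathers, whatever their number, profiles and trajectories.
\end{cor}

\begin{rem}
We do not prove that $f(s)=s^3$ itself belongs to the set of Theorem~\ref{thm:generic}. Remark~\ref{rem:cubic} explains the obstacle. The exponential rate, the radial profiles and the distinct velocities are hypotheses in one time direction only. For ground states of the cubic equation the rate is automatic \cite{CJ}. Here it is part of Definition~\ref{def:pure}.
\end{rem}

The proof of Theorem~\ref{thm:main} goes as follows. Suppose that $\bs\psi_-=0$. Then the space-time Fourier transform of $f(\psi)$ vanishes on the mass shell. We show that $f(\psi)$ is concentrated along finitely many timelike rays, so that this transform is a sum with one term for each ray. Each term is holomorphic in a complex half-space. The central step shows that such a sum can vanish only if, after the exact solitons are subtracted, \emph{every term} extends holomorphically to the whole complex mass shell. On the other hand, at large times a soliton lies in the exponential tails of its neighbors and scatters them. This creates a logarithmic singularity in its term, and gives a contradiction.

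\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects facts on solutions without radiation and on radial potentials. In Section~\ref{sec:vel} we show that such solutions have finitely many asymptotic velocities. Section~\ref{sec:sep} contains the separation theorem, which is independent of the equation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:inel}. Theorem~\ref{thm:generic} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:generic}.

\subsection{Notations}
We write $\Box=\partial_t^2-\Delta$, $\langle s\rangle=(1+s^2)^{1/2}$, $\mathcal D=\sqrt{1-\Delta}$ and $W(s)=\sin(s\mathcal D)/\mathcal D$. The ball of radius $R$ about the origin of $\R^3$ is $B_R$. The dot product on $\C^3$ is bilinear. The Littlewood-Paley projection to frequencies of size $2^m$ is $P_m$, with $P_0$ covering all low frequencies. The projection to spherical harmonics of degree $\ell$ is $\Pi_\ell$. The constants $c,C$, and those implicit in $\lesssim$, may depend on the solution.

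\section{Preliminaries}\label{sec:prelim}

\subsection{Radiation fields}\label{ssec:rad}
Let $\mathcal W$ be the space of complex-valued solutions of $\Box w+w=0$ with Schwartz data. For $w\in\mathcal W$ we have $\|\bs w(t)\|_{L^\infty}\lesssim\langle t\rangle^{-3/2}$. Let $f\in\cX$ and let $\psi$ be a solution which is bounded in $\cH$. Since $|f(s)|\lesssim s^2+|s|^3$, the function $f(\psi(t))$ is bounded in $L^1\cap L^2$. Hence
\begin{equation}\label{eq:sympl}
\frac d{dt}\int(\partial_t\psi\,w-\psi\,\partial_tw)\,dx=\int f(\psi)w\,dx=O(\langle t\rangle^{-3/2}).
\end{equation}
The integral on the left is the symplectic pairing of $e^{-tJH_0}\bs\psi(t)$ with $\bs w(0)$. So the weak limits $\bs\psi_\pm$ exist.

Suppose that, as $t\to\pm\infty$, $\bs\psi(t)$ is up to $o_\cH(1)$ a sum of a fixed number of translates of elements of a compact subset of $\cH$. Then $\bs\psi_\pm=0$, because $\bs w(t)$ is bounded in $L^2$ and tends to zero in $L^\infty$.

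We call a solution \emph{radiationless} if it is global, bounded in $\cH$, and $\bs\psi_+=\bs\psi_-=0$. Solitons are radiationless. For a radiationless solution, integration of \eqref{eq:sympl} gives
\begin{equation}\label{eq:orth}
\iint f(\psi)\,w\,dx\,dt=0\qquad\text{for all }w\in\mathcal W.
\end{equation}
It also gives, for both signs,
\begin{equation}\label{eq:duh}
P_m\psi(t)=\int_0^\infty P_mW(s)f(\psi(t\pm s))\,ds.
\end{equation}

\subsection{Regularity of radiationless solutions}

\begin{lem}\label{lem:kernel}
Let $f\in\cX_0$ and let $u$ range over a bounded subset of $H^1$. For $m\ge0$ and $s>0$,
\begin{equation}\label{eq:kernel}
\|P_mW(s)f(u)\|_{L^\infty}\lesssim\min\big(2^{m/2},\ 2^{-m/2}s^{-1},\ 2^{3m/2}s^{-3/2}\big).
\end{equation}
\end{lem}

\begin{proof}
The first bound is Bernstein's inequality. The third follows from the dispersive estimate $\|P_me^{is\mathcal D}\|_{L^1\to L^\infty}\lesssim2^{5m/2}s^{-3/2}$. For $m=0$ these two imply the second.

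Let $m\ge1$. By density and translation, it suffices to take $u\in C_c^\infty$ and to estimate the value at $x=0$. Let $A(r)$ be $r$ times the mean of $f(u)$ over the sphere $S_r=\{|x|=r\}$. Then
\[
P_mW(s)f(u)(0)=\frac2\pi\int_0^\infty\chi(2^{-m}k)\frac{\sin(s\langle k\rangle)}{\langle k\rangle}h(k)\,dk,
\]
where $\chi\in C_c^\infty(0,\infty)$ and
\[
h(k)=k\int_0^\infty\sin(kr)A(r)\,dr=\int_0^\infty\cos(kr)A'(r)\,dr.
\]
We have $\|A\|_{L^2}\lesssim\|f(u)\|_{L^2}\lesssim1$. Moreover $|f'(u)|\lesssim u^2$ and $\int_{S_r}u^4\le4\int|u|^3|\nabla u|\lesssim1$. Therefore
\[
|rA'(r)|\lesssim|A(r)|+\int_{S_r}u^2|\nabla u|\lesssim|A(r)|+\|\nabla u\|_{L^2(S_r)}.
\]
By Plancherel's theorem, $\|h/k\|_{L^2}+\|h'\|_{L^2}\lesssim1$. Now write
\[
\frac{\sin(s\langle k\rangle)}{\langle k\rangle}=-\frac1{sk}\,\partial_k\cos(s\langle k\rangle).
\]
One integration by parts and the Cauchy-Schwarz inequality give the second bound.
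\end{proof}

\begin{lem}\label{lem:reg}
Let $f\in\cX_0$ vanish on $[-\delta,\delta]$, let $\psi$ be radiationless, and put
\[
\Sigma=\{(t,x):|\psi(t,x)|\ge\delta\}.
\]
There are constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] $\psi$ is bounded and uniformly H\"older continuous on $\R^{1+3}$.
\item[(b)] For every $t$, the set $\Sigma\cap([t,t+1]\times\R^3)$ is covered by $C$ unit balls.
\item[(c)] For every $(t,x)\in\Sigma$ and each sign, there is $(t\pm s,x')\in\Sigma$ with $c\le s\le C$ and $|x'-x|\le s$.
\item[(d)] For every unit vector $e\in\R^3$, the integral of $|e\cdot\nabla\psi|^2$ over a space-time ball of radius $C$ centered on $\Sigma$ is at least $c$.
\end{enumerate}
In particular, $\Sigma\subset\{|x|\le|t|+C\}$.
\end{lem}

\begin{proof}
The integral of the right side of \eqref{eq:kernel} over $s>0$ is $O((m+1)2^{-m/2})$. By \eqref{eq:duh}, this bounds $\|P_m\psi\|_{L^\infty}$. Together with $\|P_m\partial_t\psi\|_{L^\infty}\lesssim2^{3m/2}$, this proves (a).

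By (a), $|\psi|\ge\delta/2$ on a ball $D$ of fixed radius about any point of $\Sigma$. The bound in $L^\infty_tL^2_x$ then gives (b). It also gives a translate $D+se$, with $0<s\le C$, on which the $L^2$ norm of $\psi$ is at most half of $\|\psi\|_{L^2(D)}$. Integrating $e\cdot\nabla\psi$ from $D$ to this translate proves (d).

For (c), evaluate \eqref{eq:duh} at $(t,x)\in\Sigma$ and sum over $m$. By \eqref{eq:kernel} and dominated convergence, the range $s>C$ contributes at most $\delta/4$ if $C$ is large. The operator $W(s)$ is convolution with a measure supported in $\{|x|\le s\}$, whose mass is $O(s)$ for $s\le1$. So the range $s<c$ contributes at most $\delta/4$ if $c$ is small. The remaining range cannot contribute zero, which proves (c).

The last statement follows by iterating (c) towards $t=0$ and using (b).
\end{proof}

\subsection{Spectral theory}
Let $V$ be a real, continuous, radial function supported in $\overline{B_R}$. For $\Re\omega>0$, let $\kappa=\sqrt{1+\omega^2}$ with $\Re\kappa>0$. For $s\in L^2(B_R)$, define
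\[
R_0(\omega)=(-\Delta+\kappa^2)^{-1},\qquad K(\omega)s=VR_0(\omega)s,\qquad
(\cA_\omega s)(n)=\int s(y)e^{\kappa n\cdot y}\,dy\quad(n\in\mathbb S^2).
\]
These operators commute with rotations, and so with $\Pi_\ell$.

\begin{lem}\label{lem:spec}
The following hold.
\begin{enumerate}
\item[(a)] The operator $(1-K(\omega))^{-1}$ on $L^2(B_R)$ is meromorphic for $\Re\omega>0$. It is uniformly bounded where $\Re\omega\,|\Im\omega|$ is large. For large $\ell$ and all $\omega>0$, one has $\|K(\omega)\Pi_\ell\|\le\frac12$.
\item[(b)] If $\cA_\omega s=0$, then $R_0(\omega)s=0$ outside $B_R$. If moreover $s=K(\omega)s$, then $s=0$.
\item[(c)] Let $\omega>0$. Let $\phi(y)=\sum_lc_le^{\kappa e_l\cdot y}$ be a nonempty finite sum, with distinct unit vectors $e_l$ and $c_l\ne0$. Suppose that
\[
\cA_\omega(1-K(\omega))^{-1}\Pi_\ell(V\phi)=0\qquad\text{for all large }\ell,
\]
the inverse being taken on the range of $\Pi_\ell$. Then $V=0$.
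\end{enumerate}
\end{lem}

\begin{proof}
(a) The operator $K(\omega)$ is compact and holomorphic in $\omega$, and $\|R_0(\omega)\|\le|\Im\omega^2|^{-1}$. The first two claims follow from the analytic Fredholm theorem and a Neumann series. If $\omega>0$, $s=\Pi_\ell s$ and $Y=R_0(\omega)s$, then
\[
\ell(\ell+1)R^{-2}\|Y\|_{L^2(B_R)}^2\le\|\nabla Y\|_{L^2}^2\le\|s\|_{L^2}\|Y\|_{L^2(B_R)}.
\]
This gives the third claim.

(b) Let $i_\ell$ be the modified spherical Bessel functions and $\mathsf P_\ell$ the Legendre polynomials. Recall that
\begin{equation}\label{eq:plane}
e^{\kappa n\cdot y}=\sum_\ell(2\ell+1)\,i_\ell(\kappa|y|)\,\mathsf P_\ell(n\cdot y/|y|).
\end{equation}
So $\cA_\omega s=0$ means that $s$ annihilates each product of $i_\ell(\kappa|y|)$ with a spherical harmonic of degree $\ell$. Then $s$ annihilates every solution of $(-\Delta+\kappa^2)h=0$ defined near $\overline{B_R}$. This applies to the kernel of $R_0(\omega)$ with pole outside $\overline{B_R}$.

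If also $s=K(\omega)s$, then $Y=R_0(\omega)s$ solves $(-\Delta+\kappa^2-V)Y=0$ and has compact support. Uniqueness for the radial equations gives $Y=0$, and so $s=0$.

(c) By \eqref{eq:plane}, $\Pi_\ell\phi=0$ would imply $\sum_lc_l\mathsf P_\ell(e_l\cdot e_1)=0$. Now $\mathsf P_\ell\to0$ on $(-1,1)$, $\mathsf P_\ell(\pm1)=(\pm1)^\ell$, and at most one $e_l$ equals $-e_1$. Hence $\Pi_\ell\phi\ne0$ for all large $\ell$ of at least one parity.

For such $\ell$, put $s=(1-K(\omega))^{-1}\Pi_\ell(V\phi)$ and $Y=\Pi_\ell\phi+R_0(\omega)s$. Then $(-\Delta+\kappa^2-V)Y=0$, and $Y=\Pi_\ell\phi$ outside $B_R$ by (b). So the regular solutions of the radial equations of degree $\ell$, with potentials $V$ and $0$, have the same logarithmic derivative at $r=R$.

Set $r=Re^{-x}$ and multiply the radial solution by $r^{1/2}$. The radial equation becomes
\[
-\varphi''+q_V\varphi=-\lambda^2\varphi\quad(x>0),\qquad q_V=r^2(\kappa^2-V(r)),\qquad\lambda=\ell+\tfrac12,
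\]
and the regular solution becomes the square integrable one. Let $M_V(\lambda)=\varphi'(0)/\varphi(0)$ be the Weyl function. Since $q_V\in L^1(0,\infty)$, the Volterra equation for the Jost solution shows that $M_V(\lambda)+\lambda$ is bounded and holomorphic in a half-plane $\Re\lambda>C$. Thus $M_V-M_0$ is bounded and holomorphic there, and it vanishes on an arithmetic progression. This violates the Blaschke condition, so $M_V=M_0$. The Borg-Marchenko theorem states that the Weyl function of a real integrable potential on a half-line determines the potential; see \cite{Si}. Hence $q_V=q_0$.
\end{proof}

\subsection{Subharmonic functions}\label{ssec:psh}
We use the following classical facts \cite{Hor2}. The constant $-\infty$ is counted as a plurisubharmonic function.

Let $h_n$ be plurisubharmonic functions on a domain, locally uniformly bounded above. Then the upper semicontinuous regularization $(\limsup h_n)^*$ is plurisubharmonic. Hartogs' lemma states that if $\limsup h_n\le a$ everywhere, then on each compact set $h_n\le a+\epsilon$ for large $n$.

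A subharmonic function on a punctured disc which is bounded above extends subharmonically to the disc. A plurisubharmonic function on $\C^2$ which is bounded above is constant. The same therefore holds on $(\C\setminus\{0\})\times\C$.

\section{Asymptotic velocities}\label{sec:vel}

In this section we locate the nonlinear region of a radiationless solution. This is what allows us to make no assumption on the outcome of a collision.

\begin{prop}\label{prop:vel}
In the setting of Lemma~\ref{lem:reg}, there is a finite set $\cV\subset\{|\beta|<1\}$ such that
\[
\dist(x/t,\cV)\to0\qquad\text{as }|t|\to\infty,\ (t,x)\in\Sigma.
\]
\end{prop}

\begin{proof}
By time reversal it suffices to consider $t\to+\infty$. We may assume $\Sigma\ne\emptyset$. Let $F(s)=\int_0^sf$, and raise indices with $g=\operatorname{diag}(-1,1,1,1)$. The energy-momentum tensor
\[
\Theta^{ab}=\partial^a\psi\,\partial^b\psi+g^{ab}\cL,\qquad \cL=\tfrac12\big((\partial_t\psi)^2-|\nabla\psi|^2-\psi^2\big)+F(\psi),
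\]
belongs to $L^\infty_tL^1_x$ and satisfies $\partial_a\Theta^{ab}=0$. The equation also gives
\begin{equation}\label{eq:lag}
\cL=\tfrac14\Box(\psi^2)+F(\psi)-\tfrac12\psi f(\psi),
\end{equation}
where the last two terms vanish outside $\Sigma$.

Let $m_t$ be the image of the measure $\Theta^{00}(t,x)\,dx$ under $x\mapsto x/t$. For $\phi\in C_c^\infty(\R^3)$, put
\[
\Psi(t,x)=t\,\phi(x/t),\qquad I_\phi(t)=\int\Psi\,\Theta^{00}\,dx=t\int\phi\,dm_t.
\]
Then $I_\phi'$ is bounded, and
\begin{equation}\label{eq:virial}
I_\phi''(t)=\int\Theta^{ab}\,\partial_a\partial_b\Psi\,dx.
\end{equation}
The Hessian of $\Psi$ is nonnegative wherever that of $\phi$ is.

Outside the cone $\{|x|\le t+C\}$ the equation is linear. So the energy in $\{|x|\ge t+R\}$ is nonincreasing for large $R$. Also, if $\chi$ is smooth, bounded, nondecreasing and zero on $[0,\frac32]$, then for large $t$
\[
\frac d{dt}\int\chi(|x|/t)\,\Theta^{00}\,dx\le-\frac1{2t}\int\chi'(|x|/t)\,\Theta^{00}\,dx.
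\]
Consequently
\begin{equation}\label{eq:ext}
\int^\infty\frac{dt}t\int_{2t\le|x|\le3t}|\nabla_{t,x}\psi|^2\,dx<\infty.
\end{equation}

\smallskip
\noindent{\bf Step 1: limits at large scales.}
Let $s_n\to\infty$, and rescale densities by $h\mapsto s_n^3h(s_nt,s_nx)$. After passing to a subsequence, the rescalings of $\Theta^{ab}$, $\partial^a\psi\,\partial^b\psi$ and $\cL$ converge weakly to measures $\bar\Theta$, $\bar\nu$ and $\bar\cL$ on $\{t>0\}$. We may also assume that the sets $\Sigma/s_n$ converge locally to a closed set $\bar\Sigma$. Since $I'_\phi$ is bounded, $m_{s_nt}$ converges weakly, for every $t>0$, to a measure $\bar m_t$. This measure is weakly continuous in $t$. All these limits are supported in $\{|x|\le t\}$, or in the closed unit ball in the case of $\bar m_t$. We claim:
\begin{enumerate}
\item[(i)] Each point of $\bar\Sigma$ lies on the graph of a $1$-Lipschitz curve $y:(0,\infty)\to\R^3$ contained in $\bar\Sigma$. Every such curve satisfies $|y'|<1$ almost everywhere.
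\item[(ii)] $\bar\Theta$ is nonnegative as a quadratic form. In particular $\bar m_t\ge0$.
\item[(iii)] If $(t,x)\in\bar\Sigma$, then $\bar m_t(\{x/t\})\ge c_1$, where $c_1>0$ depends only on $\psi$.
\end{enumerate}

The curves in (i) are limits of the chains obtained by iterating Lemma~\ref{lem:reg}(c). By Lemma~\ref{lem:reg}(b) and (c), the time slices of $\bar\Sigma$ have a bounded number of points. On a set of times of diameter less than $1/(4k)$ at which these points are $1/k$-separated, $\bar\Sigma$ is a finite union of $1$-Lipschitz graphs. So $\bar\Sigma$ is covered by countably many $1$-Lipschitz curves.

The measure $\bar\Theta=\bar\nu+g\bar\cL$ is divergence free, and $\bar\nu\ge0$. By \eqref{eq:lag}, $\bar\cL$ is supported in $\bar\Sigma$. Thus $\bar\Theta\ge0$ outside $\bar\Sigma$.

Let $y$ be any $1$-Lipschitz curve. The restrictions of $\bar\Theta,\bar\nu,\bar\cL$ to its graph have bounded densities $\theta,\nu,l$ with respect to $dt$. For almost every $t$, the curve is differentiable at $t$, the point $t$ is a Lebesgue point of these densities, and the remaining parts of the measures give mass $o(r)$ to the ball of radius $r$ about $(t,y(t))$. Zooming in at such a point, we find that the constant matrix $\theta(t)$, spread uniformly on the tangent line, is divergence free. So it annihilates the covectors normal to this line. Being symmetric, it has the form
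\[
\nu+lg=\theta=E\,X\otimes X,\qquad X=(1,y'(t)),\quad E\in\R.
\]
Suppose that $(t,y(t))\in\bar\Sigma$. Summing Lemma~\ref{lem:reg}(d) along a chain gives $\nu(e,e)\ge c_1$ for every spatial unit vector $e$. Taking $e\perp y'$, we get $l\le-c_1$. Testing with the covector $(1,-sy')$, where $0\le s<1$, now gives
\[
E\,(1-s|y'|^2)^2\ge c_1(1-s^2|y'|^2).
\]
The value $s=0$ yields $E\ge c_1$, and the limit $s\to1$ excludes $|y'|=1$.

This proves (i) and (ii). It also proves (iii) at almost every point of each curve in (i). By weak continuity and positivity of $\bar m_t$, (iii) holds at every point.

\smallskip
\noindent{\bf Step 2: choice of the velocities.}
Fix $\phi_0\in C_c^\infty(B_3)$ with $\phi_0(z)=|z|^2$ on $B_2$. Choose $s_n$ so that
\[
\int\phi_0\,dm_{s_n}\to a:=\limsup_{t\to\infty}\int\phi_0\,dm_t,
\]
and apply Step 1. By \eqref{eq:virial} and (ii), the function $t\int\phi_0\,d\bar m_t-at$ is convex. It is nonpositive and vanishes at $t=1$, so it vanishes identically.

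For any test function $\phi$, the functions $C\phi_0\pm\phi$ are convex on $B_2$ when $C$ is large. So $t\int\phi\,d\bar m_t$ is both convex and concave. It is also $O(t)$. Therefore $\bar m_t=\bar m$ does not depend on $t$. By (i) and (iii), $\bar\Sigma$ is a finite union of rays $\{x=\beta t\}$ with $|\beta|<1$. Let $\cV$ be the set of their velocities.

\smallskip
\noindent{\bf Step 3: trapping.}
Suppose that the conclusion fails for this set $\cV$. Then, for every small $\epsilon>0$ and every $n$, there is a first time $t_n\ge s_n$ at which some point $(t_n,x_n)\in\Sigma$ satisfies $\dist(x_n/t_n,\cV)\ge\epsilon$. Step 2 gives $t_n/s_n\to\infty$. Lemma~\ref{lem:reg}(c), applied backwards in time, gives $\dist(x_n/t_n,\cV)\to\epsilon$.

Choose a smooth convex function $q$ on $[0,\infty)$ with
\[
q=0\ \text{ on }[0,1],\qquad q(r)=r^2\ \text{ for }r\ge3,\qquad q(r)\le r^2.
\]
Put
\[
\Gamma(z)=q(|z|)-|z|^2\le0,\qquad \phi(z)=\phi_0(z)+\epsilon^2\sum_{\beta\in\cV}\Gamma\Big(\frac{z-\beta}\epsilon\Big).
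\]
Then $\phi$ is convex on $B_2$ and affine on each ball $\{|z-\beta|\le\epsilon\}$. So $\Box\Psi=0$ on $\Sigma$ for $s_n\le t<t_n$. For these times, \eqref{eq:lag} and \eqref{eq:virial} give
\[
I_\phi''=\int\partial^a\psi\,\partial^b\psi\,\partial_a\partial_b\Psi\,dx
-\frac14\frac d{dt}\int\big(\partial_t(\psi^2)\,\Box\Psi-\psi^2\,\partial_t\Box\Psi\big)dx
-\frac14\int\psi^2\,\Box^2\Psi\,dx.
\]
The first integral is nonnegative up to a term which is integrable in time by \eqref{eq:ext}. The second integral is $O(t^{-1})$, and the third is $O(t^{-3})$. Hence
\[
I_\phi'(t')\ge I_\phi'(t)-o(1)\qquad\text{for }s_n\le t\le t'\le t_n,\ \text{ as }n\to\infty.
\]
By Step 2, the mean of $I_\phi'$ over $[s_n,2s_n]$ tends to $\int\phi\,d\bar m$. Integrating up to $t_n$, we get
\[
\liminf_{n\to\infty}\int\phi\,dm_{t_n}\ge\int\phi\,d\bar m.
\]

Now apply Step 1 to the sequence $t_n$, and let $m'$ be the limit of $m_{t_n}$. Since $\int\phi_0\,dm'\le a=\int\phi_0\,d\bar m$, we obtain
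\[
\int(\phi-\phi_0)\,dm'\ge\int(\phi-\phi_0)\,d\bar m.
\]
The measure $m'$ is nonnegative and has an atom of mass at least $c_1$ at distance $\epsilon$ from $\cV$. So the left side is at most $-c_1\epsilon^2$. Since $\Gamma(0)=0$, the right side is at least
\[
-C\epsilon^2\,\bar m\big(\{0<\dist(z,\cV)\le3\epsilon\}\big)=-o(\epsilon^2).
\]
This is a contradiction for small $\epsilon$.
\end{proof}

\section{Separation of singularities on the mass shell}\label{sec:sep}

The exponential $e^{\omega t+p\cdot x}$ solves the free equation exactly when $(\omega,p)$ lies on the complex mass shell
\[
\cM=\{(\omega,p)\in\C\times\C^3:\ p\cdot p=1+\omega^2\}.
\]
This is a connected complex manifold of dimension three. Along the ray $x=\beta t$, the exponential equals $e^{\lambda_\beta t}$, where
\[
\lambda_\beta=\omega+p\cdot\beta.
\]

Fix $\rho>0$ and a finite set $\cV\subset\{|\beta|<1\}$. Choose the axes so that the projection $\beta\mapsto(\beta^1,\beta^2)$ is injective on $\cV\cup\{0\}$. On the part of $\cM$ where $|\omega|>2$ and $|p_3|<1$, we use holomorphic coordinates $(\omega,\theta,q)$, with $\theta\in\C/2\pi\mathbb Z$:
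\begin{equation}\label{eq:coord}
p=(\kappa\cos\theta,\ \kappa\sin\theta,\ q),\qquad \kappa=\omega\sqrt{1+(1-q^2)\omega^{-2}}=\omega+O(|\omega|^{-1}).
\end{equation}
For real $\theta$,
\[
\Re\lambda_\beta=(1+\beta^1\cos\theta+\beta^2\sin\theta)\Re\omega+O(|q|+|\omega|^{-1}).
\]
So if $\eta\in(0,\rho/4)$ is small and $C_0$ is large, then for real $\theta$, $|q|<\eta$, $|\omega|>C_0$ and all $\beta\in\cV$,
\begin{equation}\label{eq:overlap}
\Re\lambda_\beta<\rho\ \text{ if }\Re\omega<\rho/4,\qquad\qquad \Re\lambda_\beta>0\ \text{ if }\Re\omega>\rho/8.
\end{equation}
For any such $\eta$ and $C_0$, we set
\[
\mathcal O=\{\rho/8<\Re\omega<\rho/4,\ \ |\omega|>C_0,\ \ \theta\in\R,\ \ |q|<\eta\}.
\]

\begin{thm}\label{thm:sep}
For each $\beta\in\cV$, let $G^+_\beta$ be holomorphic on $\cM\cap\{\Re\lambda_\beta<\rho\}$, and let $G^-_\beta$ be holomorphic on $\cM\cap\{\Re\lambda_\beta>0\}$. Suppose that
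\begin{equation}\label{eq:sum}
\sum_{\beta\in\cV}(G^+_\beta+G^-_\beta)=0\qquad\text{on }\mathcal O.
\end{equation}
Then every $G_\beta^\pm$ extends holomorphically to $\cM$.
\end{thm}

\begin{proof}
Suppose first that $\cV=\{0\}$. Then $G_0^++G_0^-$ vanishes on the connected set $\cM\cap\{0<\Re\omega<\rho\}$. So $G_0^+$ and $-G_0^-$ continue each other to all of $\cM$.

Otherwise let $v\in(0,1)$ be the largest of the numbers $|(\beta^1,\beta^2)|$, $\beta\in\cV$. Define $\sigma_0>0$ by $v\cosh\sigma_0=1$. It suffices to prove the conclusion for one velocity $\beta$ at which this maximum is attained. Indeed, $G_\beta^++G_\beta^-$ can then be absorbed into one of the remaining terms, and we conclude by induction on the cardinality of $\cV$.

\smallskip
\noindent{\bf Step 1: the width of analyticity in the angle.}
By \eqref{eq:overlap} and \eqref{eq:sum}, the formulas
\[
\Phi=\sum_\beta G_\beta^+\quad(\Re\omega<\rho/4),\qquad\qquad\Phi=-\sum_\beta G^-_\beta\quad(\Re\omega>\rho/8)
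\]
define a holomorphic function near $\{|\omega|>C_0,\ \theta\in\R,\ |q|<\eta\}$. Let $\Phi_n(\omega,q)$, $n\in\mathbb Z$, be its Fourier coefficients in $\theta$. Fix $q$ and put
\[
h(\zeta)=\Big(\limsup_{|n|\to\infty}\frac1{|n|}\log|\Phi_n(1/\zeta,q)|\Big)^*,\qquad0<|\zeta|<1/C_0.
\]
This function is subharmonic and nonpositive. So it extends subharmonically across $\zeta=0$. The constants below do not depend on $q$.

Let $\zeta=1/\omega$ be real and small, and let $|\Im\theta|\le\sigma\le\sigma_0+1$. By \eqref{eq:coord}, for every $\beta\in\cV$,
\[
|\zeta\lambda_\beta-1|\le v\cosh\sigma+\eta|\zeta|+C\zeta^2.
\]
Hence the closed strip $\{|\Im\theta|\le\sigma\}$ lies in the domain
\begin{align*}
&\text{of all }G^-_\beta,\quad\text{if }\zeta>0\text{ and }v\cosh\sigma<1-\eta|\zeta|-C\zeta^2;\\
&\text{of all }G^+_\beta,\quad\text{if }\zeta<0\text{ and }v\cosh\sigma<1+(\rho-\eta)|\zeta|-C\zeta^2.
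\end{align*}
In either case this remains true for nearby complex $\zeta$, so $h(\zeta)\le-\sigma$. With $c_0=(v\sinh\sigma_0)^{-1}$, we obtain for small $\zeta>0$
\[
h(\zeta)\le-\sigma_0+c_0\eta\zeta+C\zeta^2,\qquad h(-\zeta)\le-\sigma_0-c_0(\rho-\eta)\zeta+C\zeta^2.
\]
Since $\eta<\rho/4$, the even subharmonic function $H(\zeta)=h(\zeta)+h(-\zeta)+2\sigma_0$ satisfies, for some $c,r_0>0$,
\begin{equation}\label{eq:H}
H\le2\sigma_0\ \text{ for }|\zeta|\le r_0,\qquad H(\zeta)\le-c|\zeta|\ \text{ for real }\zeta\text{ with }0<|\zeta|\le r_0.
\end{equation}

\smallskip
\noindent{\bf Step 2: a uniform gain.}
We use the logarithmic gain familiar from Carlson's theorem. The function
\[
U(\zeta)=\tfrac2\pi\Im\big(\zeta\log(\zeta/i)\big)
\]
is harmonic in the upper half-plane and equals $-|\zeta|$ on the real axis. Moreover
\[
U(re^{i\varphi})=\tfrac2\pi\,r\log r\,\sin\varphi+O(r).
\]
By \eqref{eq:H}, $H-cU$ is bounded above in the upper half-disc of radius $r_0$. It is nonpositive on the diameter, except perhaps at $0$. So it is at most a constant times the harmonic measure of the semicircle, and therefore $H\le cU+C|\zeta|$.

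Since $H$ is even, its mean over the circle $|\zeta|=r$ is at most $c'r\log r+Cr$, with $c'>0$. This is negative for small $r$. Fix such an $r$. Then the mean of $h$ over this circle is at most $-\sigma_0-3\epsilon$ for some $\epsilon>0$. As $h\le0$, Poisson's inequality gives
\[
h(\zeta)\le-\frac{r-|\zeta|}{r+|\zeta|}\,(\sigma_0+3\epsilon)\le-\sigma_0-2\epsilon\qquad\text{for }|\zeta|<r_1,
\]
with $r_1>0$ independent of $q$. By Hartogs' lemma, the Fourier series of $\Phi$ converges locally uniformly on
\begin{equation}\label{eq:big}
\{|\omega|>1/r_1,\ \ |\Im\theta|<\sigma_0+\epsilon,\ \ |q|<\eta\}.
\end{equation}
So $\Phi$ extends holomorphically to this open subset of $\cM$.

\smallskip
\noindent{\bf Step 3: isolating an extreme velocity.}
Rotating about the third axis, we may assume that $\beta=(v,0,\beta^3)\in\cV$. Every other $\tilde\beta\in\cV$ then has $\tilde\beta^1<v$. Let $\gamma=(1-v^2)^{-1/2}$ and
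\[
\omega'=\gamma(\omega+vp_1),\qquad p_1'=\gamma(p_1+v\omega),\qquad z=p_1'+ip_2,\qquad\lambda=\lambda_\beta,\qquad q=p_3.
\]
On $\cM$ we have
\[
\omega'=\gamma(\lambda-\beta^3q),\qquad z\,(p_1'-ip_2)=1+\omega'^2-q^2.
\]
So $(\lambda,z,q)\in\C\times(\C\setminus\{0\})\times\C$ are global holomorphic coordinates on $\cM\setminus\{z=0\}$. As $z\to\infty$ with $\lambda$ and $q$ bounded,
\begin{equation}\label{eq:largez}
\omega=-\frac{\gamma v}2z+O(1),\qquad p_1=\frac\gamma2z+O(1),\qquad
\lambda_{\tilde\beta}=\frac z2\big(\gamma(\tilde\beta^1-v)-i\tilde\beta^2\big)+O(1).
\end{equation}
In particular $\cos\theta=p_1/\kappa\to-1/v$, so that $|\Im\theta|\to\sigma_0$.

Let $D>1$ be arbitrary. Take $z_0>0$ large. By \eqref{eq:largez}, all points with $|\lambda+1|\le D$ and $(z,q)$ near $(z_0,0)$ lie in the set \eqref{eq:big}. They also satisfy $\Re\lambda_{\tilde\beta}<0$ for every $\tilde\beta\ne\beta$. So the function
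\begin{equation}\label{eq:diff}
\Phi-\sum_{\tilde\beta\ne\beta}G^+_{\tilde\beta}
\end{equation}
is holomorphic at these points.

We check that \eqref{eq:diff} coincides with $G_\beta^+$ near $(\lambda,z,q)=(-1,z_0,0)$. At this point $\omega$ and $\kappa$ are negative, $\cos\theta=-\cosh\sigma$ with $\sigma=|\Im\theta|$, and $\omega+v|\kappa|\cosh\sigma=-1$. Keeping $\omega$ and $q$ fixed, we therefore have $\Re\lambda_{\tilde\beta}\le-1$ for all $\tilde\beta\in\cV$ and all angles with imaginary part in $[-\sigma,\sigma]$. So the identity $\Phi=\sum_{\tilde\beta\in\cV} G^+_{\tilde\beta}$ extends from real angles to a neighborhood of our point.

\smallskip
\noindent{\bf Step 4: extension to the whole shell.}
Expand
\[
G^+_\beta=\sum_{n\ge0}a_n(z,q)(\lambda+1)^n.
\]
The coefficients are holomorphic on $(\C\setminus\{0\})\times\C$. They are locally uniformly bounded, because the disc $|\lambda+1|\le1$ lies in $\{\Re\lambda<\rho\}$. The function
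\[
\Big(\limsup_{n\to\infty}\frac1n\log|a_n|\Big)^*
\]
is thus plurisubharmonic and nonpositive, and hence constant. By Step 3, it is at most $-\log D$ on an open set. Since $D$ is arbitrary, the constant is $-\infty$. By Hartogs' lemma the series converges locally uniformly for all $\lambda$. So $G_\beta^+$ extends to $\cM\setminus\{p_1'+ip_2=0\}$.

The same argument with $z=p_1'-ip_2$ extends it to $\cM\setminus\{p_1'-ip_2=0\}$. The two extensions agree on the intersection of these sets, which is connected. The remaining set $\{p_1'=p_2=0\}$ has complex codimension two in $\cM$ and is removable.

For $G^-_\beta$, we repeat Steps 3 and 4 with $-\Phi$ in place of $\Phi$, with $z_0$ large and negative, and with expansions about $\lambda=1$.
\end{proof}

\begin{rem}
The theorem is false in one space dimension. There the sets $\{\lambda_\beta=\text{const}\}$ meet the shell in finitely many points, so poles that belong to different velocities can cancel.
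\end{rem}

\section{Inelasticity of collisions}\label{sec:inel}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\bs\psi$ is bounded and that $\bs\psi_-=0$. By \eqref{eq:pure} we also have $\bs\psi_+=0$, so $\psi$ is radiationless. Put
\[
u=\psi-\sum_j\cQ_j,\qquad S=f(\psi)-\sum_jf(\cQ_j),\qquad\text{so that}\quad\Box u+u=S.
\]

\smallskip
\noindent{\bf Step 1: the source.}
The rest frame of the $j$-th soliton has coordinates
\[
\tau_j=\gamma_j\big(t-\beta_j\cdot(x-x_j)\big),\qquad y_j=\Lambda_{\beta_j}(x-x_j-\beta_jt).
\]
Let $f$ vanish on $[-\delta,\delta]$. Fix $R$ such that $|Q_j(y)|\le\delta/(2N)$ for $|y|\ge R$ and all $j$. In this region $Q_j$ solves the linear equation, so
\begin{equation}\label{eq:tail}
Q_j(y)=C_j\frac{e^{-|y|}}{|y|}\qquad(|y|\ge R).
\end{equation}
Here $C_j\ne0$, by uniqueness for the radial equation.

We interpolate \eqref{eq:pure} with Lemma~\ref{lem:reg}(a) and decrease $\rho$. This gives $\|u(t)\|_{L^\infty}\lesssim e^{-\rho t}$ for $t\ge0$. So for large $t$, the source $S$ is supported in the disjoint tubes $\mathcal T_j=\{|y_j|\le R\}$. In $\mathcal T_j$, after decreasing $\rho$ again, we have for large $t$
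\begin{equation}\label{eq:local}
S=V_ju_j+O(u_j^2),\qquad V_j=f'(Q_j(y_j)),\qquad u_j=u+\sum_{l\ne j}\cQ_l=O(e^{-\rho t}).
\end{equation}
In particular $|S|\lesssim e^{-\rho t}$ for $t\ge0$. For $t\le0$, the function $S$ is bounded.

Let $\cV$ be the set of Proposition~\ref{prop:vel}, enlarged by $\beta_1,\dots,\beta_N$. Then $\dist(x/t,\cV)\to0$ on the support of $S$ as $|t|\to\infty$. In particular this support lies in $\{|x|\le v_1|t|+C\}$ for some $v_1<1$.

Split $S$ into pieces $S_\beta^\pm$ according to the sign of $t$ and the element $\beta\in\cV$ nearest to $x/t$. Put
\[
G_\beta^\pm(\omega,p)=\iint S_\beta^\pm\,e^{\omega t+p\cdot x}\,dx\,dt.
\]
On the support of $S^\pm_\beta$ we have $x=\beta t+o(|t|)$ as $|t|\to\infty$. So $G^+_\beta$ is holomorphic for $\Re\lambda_\beta<\rho$, and $G_\beta^-$ is holomorphic for $\Re\lambda_\beta>0$.

\smallskip
\noindent{\bf Step 2: the absence of radiation.}
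We verify \eqref{eq:sum}, with the axes chosen as in Section~\ref{sec:sep}. In the coordinates \eqref{eq:coord}, let $\theta$ be real, let $q$ be imaginary with $|q|<\eta$, and let $\omega=a+i\xi$ with $0\le a<\rho/4$ and $|\xi|$ large. Then $\kappa$ is imaginary when $a=0$, and $\partial_\omega\kappa=1+O(|\omega|^{-2})$. So, for some $v_2<1$, we have on the support of $S$
\[
|e^{\omega t+p\cdot x}|\lesssim e^{a(t+v_2|t|)},\qquad|\partial_\xi(\omega t+p\cdot x)|\ge(1-v_2)|t|-C.
\]
Hence $\widehat S=\iint Se^{\omega t+p\cdot x}\,dx\,dt$ is holomorphic in $\omega$ for $0<a<\rho/4$, and it is $O(a^{-4})$.

For a test function $\varphi$ of $(\xi,\theta,\Im q)$ supported in this range, put
\[
w_a(t,x)=\int\varphi\;e^{\omega t+p\cdot x}\,d\xi\,d\theta\,d\Im q.
\]
Then $w_0\in\mathcal W$. Repeated integration by parts in $\xi$ gives $|w_a|\lesssim\langle t\rangle^{-5}e^{a(t+v_2|t|)}$ on the support of $S$. We apply dominated convergence, and then \eqref{eq:orth} for $\psi$ and for each $\cQ_j$:
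\[
\lim_{a\downarrow0}\int\varphi\,\widehat S\,d\xi\,d\theta\,d\Im q=\iint Sw_0\,dx\,dt=0.
\]
A holomorphic function of one variable with zero distributional boundary value on an interval vanishes \cite[Theorem 3.1.15]{Hor1}. Taking $\varphi$ of product form, we conclude that $\widehat S=0$ for $0<a<\rho/4$. This is \eqref{eq:sum} for imaginary $q$, with $C_0$ large. It extends to all $|q|<\eta$ by analyticity.

By Theorem~\ref{thm:sep}, each $G^+_{\beta_j}$ extends holomorphically to $\cM$.

Fix a large $\tau_0$, and let $S_j$ be the restriction of $S$ to $\mathcal T_j\cap\{\tau_j\ge\tau_0\}$. It differs from $S^+_{\beta_j}$ by a bounded function of compact support. In the coordinates $(\tau,y)=(\tau_j,y_j)$, we write
\[
\widetilde S_j(\omega)=\int e^{\omega\tau}S_j(\tau,\cdot)\,d\tau\in L^2(B_R),
\]
and similarly for other functions. The shell $\cM$ is Lorentz invariant. So we have proved:
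\begin{equation}\label{eq:entire}
\omega\mapsto\cA_\omega\widetilde S_j(\omega)\in L^2(\mathbb S^2)\ \text{ extends holomorphically to }\{\Re\omega>0\}.
\end{equation}

\smallskip
\noindent{\bf Step 3: the equation near one soliton.}
Let $\vartheta_{jl}>0$ be the relative rapidities, defined by $\cosh\vartheta_{jl}=\gamma_j\gamma_l(1-\beta_j\cdot\beta_l)$. Put
\[
\vartheta=\min_{j\ne l}\vartheta_{jl},\qquad\mu=\sinh\vartheta.
\]
This is where we use $N\ge2$. In the rest frame of the $j$-th soliton, the $l$-th one has velocity $e_l\tanh\vartheta_{jl}$ for some unit vector $e_l$. In $\mathcal T_j$, as $\tau\to\infty$,
\[
|y_l|=\tau\sinh\vartheta_{jl}-(e_l\cdot y)\cosh\vartheta_{jl}+\mathrm{const}+O(1/\tau),\qquad\tau_l=\tau\cosh\vartheta_{jl}+O(1).
\]
By \eqref{eq:tail}, there are constants $c_l\ne0$ such that
\begin{equation}\label{eq:incident}
\cQ_l=\frac{c_l}\tau\,e^{-\tau\sinh\vartheta_{jl}}\,e^{(e_l\cdot y)\cosh\vartheta_{jl}}\big(1+O(1/\tau)\big)\qquad\text{in }\mathcal T_j.
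\end{equation}

Let $\cG h(t)=\int_t^\infty W(s-t)h(s)\,ds$ be the advanced propagator. It is Lorentz invariant, and the value of $\cG h$ at a point depends only on the values of $h$ in the future cone of that point. By \eqref{eq:pure}, we have $u=\cG S=\sum_l\cG S_l$ for large $t$.

Let $a_*\in(0,\mu]$ be the supremum of the numbers $a\le\mu$ such that $e^{a\tau_j}S_j\in L^2(\R^{1+3})$ for all $j$. Let $0<a<a_*$. The energy inequality gives
\[
\|\cG S_j(\tau)\|_{L^2_y}\le\int_\tau^\infty\|S_j(\tau')\|_{L^2_y}\,d\tau'\lesssim\min(1,e^{-a\tau}).
\]
For $l\ne j$, consider the piece $\mathcal T_j\cap\{\tau\le\tau_j\le\tau+1\}$. By the formulas for $|y_l|$ and $\tau_l$, its future cone meets $\mathcal T_l$ only where $\tau_l\ge e^{\vartheta_{jl}}\tau-C$. So the energy inequality in the rest frame of the $l$-th soliton gives
\[
\|\cG S_l\|_{L^2(\mathcal T_j\cap\{\tau\le\tau_j\le\tau+1\})}\lesssim\exp(-ae^{\vartheta}\tau).
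\]
These bounds and \eqref{eq:incident} show that the $L^2$ norm of $u_j$ on this piece is $O(e^{-a\tau})$. By \eqref{eq:local}, that of $u_j^2$ is $O(e^{-(a+\rho)\tau})$.

We insert $u=\sum_l\cG S_l$ in \eqref{eq:local}. With $\epsilon=\min(\rho,(e^\vartheta-1)a_*)$, we obtain on $\R\times B_R$
\begin{equation}\label{eq:E}
S_j-V_j\cG S_j=E_j=\mathbf 1_{\tau\ge\tau_0}V_j\sum_{l\ne j}\cQ_l+E_j',\qquad e^{a\tau}E_j'\in L^2\ \text{ for }0<a<a_*+\epsilon.
\end{equation}
Let $K_j$ be the operator of Lemma~\ref{lem:spec} for $V=V_j$. The transform of $\cG S_j$ is $R_0(\omega)\widetilde S_j(\omega)$. Therefore
\begin{equation}\label{eq:LS}
(1-K_j(\omega))\,\widetilde S_j(\omega)=\widetilde E_j(\omega),\qquad0<\Re\omega<a_*.
\end{equation}

\smallskip
\noindent{\bf Step 4: the source decays as fast as the tails.}
Suppose that $a_*<\mu$, and let $a_1=\min(\mu,a_*+\epsilon)$. By \eqref{eq:incident} and \eqref{eq:E}, we have $e^{a\tau}E_j\in L^2$ for $0<a<a_1$. By \eqref{eq:LS} and Lemma~\ref{lem:spec}(a), $\widetilde S_j$ extends meromorphically to the strip $0<\Re\omega<a_1$.

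Suppose that it has a pole at $\omega_0$, with leading Laurent coefficient $s\ne0$. Then $s=K_j(\omega_0)s$ by \eqref{eq:LS}, and $\cA_{\omega_0}s=0$ by \eqref{eq:entire}. This contradicts Lemma~\ref{lem:spec}(b).

So $\widetilde S_j$ is holomorphic in the strip. By Lemma~\ref{lem:spec}(a), it is square integrable on vertical lines, uniformly in each closed substrip. The Paley-Wiener theorem gives $e^{a\tau}S_j\in L^2$ for all $a<a_1$. This holds for every $j$, which contradicts the definition of $a_*$. Thus $a_*=\mu$.

\smallskip
\noindent{\bf Step 5: the tails are scattered.}
Choose $j$ such that $\vartheta_{jl}=\vartheta$ for some $l$. Put
\[
\phi(y)=\sum_{l:\ \vartheta_{jl}=\vartheta}c_l\,e^{\sqrt{1+\mu^2}\;e_l\cdot y}.
\]
The vectors $e_l$ in this sum are distinct, because the velocities are distinct. By \eqref{eq:incident} and \eqref{eq:E}, as $\omega\uparrow\mu$ along the real axis,
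\[
\widetilde E_j(\omega)=\log\frac1{\mu-\omega}\;V_j\phi+O_{L^2}(1).
\]
Let $\ell$ be large. By \eqref{eq:LS} and Lemma~\ref{lem:spec}(a),
\[
\Pi_\ell\,\cA_\omega\widetilde S_j(\omega)=\log\frac1{\mu-\omega}\,\Big(\cA_\mu(1-K_j(\mu))^{-1}\Pi_\ell(V_j\phi)+o(1)\Big).
\]
By \eqref{eq:entire}, the left side stays bounded. So the hypothesis of Lemma~\ref{lem:spec}(c) holds, and $V_j=f'(Q_j)=0$. Then $f(Q_j)$ is constant, and hence zero. This gives $-\Delta Q_j+Q_j=0$ and so $Q_j=0$, a contradiction.
\end{proof}

\begin{rem}\label{rem:cubic}
Theorem~\ref{thm:sep} uses points of $\cM$ with arbitrarily large $\Re p$. The transforms $G^\pm_\beta$ are defined at these points because $f(\psi)$ vanishes away from the rays. For $f(s)=s^3$, the source decays away from the solitons only at a finite exponential rate, and this restricts $\Re p$ to a bounded set. That is the main obstacle to treating the exact cubic equation.
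\end{rem}

\section{Generic nonlinearities}\label{sec:generic}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Say that a global pure $N$-soliton is \emph{of class $n$} if $2\le N\le n$ and
\begin{gather*}
\sup_{t\in\R}\|\bs\psi(t)\|_\cH\le n,\qquad\Big\|\bs\psi(t)-\sum_j\bs\cQ_j(t)\Big\|_\cH\le ne^{-t/n}\quad(t\ge0),\\
\|Q_j\|_{H^1}\le n,\quad\|Q_j\|_{L^2(B_n)}\ge\tfrac1n,\quad|x_j|\le n,\quad|\beta_j|\le1-\tfrac1n,\quad|\beta_j-\beta_l|\ge\tfrac1n\quad(j\ne l).
\end{gather*}
Let $\mathcal B_n$ be the set of $f\in\cX$ for which there is a solution of class $n$ satisfying \eqref{eq:orth}. For a solution of class $n$ we have $\bs\psi_+=0$. So by \eqref{eq:sympl}, condition \eqref{eq:orth} is equivalent to $\bs\psi_-=0$. Hence the conclusion of Theorem~\ref{thm:main} fails for $f$ exactly when $f\in\bigcup_n\mathcal B_n$.

We show that $\mathcal B_n$ is closed. Let $f_k\in\mathcal B_n$ converge to $f$ in $\cX$, and let $\psi_k$ be corresponding solutions. After passing to a subsequence, $N$ is constant and the velocities and positions converge. We may also assume that the profiles converge weakly in $H^1$, and hence strongly in $L^3_{\rm loc}$. Their limits are radial bound states for $f$ and satisfy the same bounds.

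The derivatives $\partial_t\bs\psi_k$ are bounded in $L^2\times H^{-1}$. By the Arzel\`a-Ascoli theorem, we may assume that $\bs\psi_k(t)\rightharpoonup\bs\psi(t)$ in $\cH$ for every $t$. Then $f_k(\psi_k(t))\to f(\psi(t))$ in $L^1_{\rm loc}$, and these functions are bounded in $L^1\cap L^2$. So $\psi$ solves \eqref{eq:kg}. It is of class $n$, by weak lower semicontinuity of the norm.

Finally, let $w\in\mathcal W$. Then $w(t)$ tends to zero at spatial infinity, and $\|w(t)\|_{L^\infty}$ is integrable in $t$. So \eqref{eq:orth} passes to the limit, and $f\in\mathcal B_n$.

By Theorem~\ref{thm:main}, the complement of $\bigcup_n\mathcal B_n$ contains the dense subspace $\cX_0$. It is therefore a dense $G_\delta$ set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Such a decomposition would make $\bs\psi$ global and bounded in $\cH$. By Section~\ref{ssec:rad}, it would also give $\bs\psi_-=0$.
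\end{proof}

\begin{rem}
The same compactness argument gives a uniform lower bound. For $f$ as in Corollary~\ref{cor:main} and every $n$, there is $c(f,n)>0$ such that $\|\bs\psi_-\|_\cH\ge c(f,n)$ for all solutions of class $n$. The proof of Theorem~\ref{thm:generic} also applies to any complete metric space continuously embedded in $\cX$ in which the functions vanishing near zero are dense. One example is the subspace of odd nonlinearities.
\end{rem}

\end{document}
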